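# The London–Casimir–Polder Crossover and Many-Body Dispersion Forces in the Pauli–Fierz Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use Pizzo multiscale analysis with complex coupling constants, in the form given by Ballesteros, Deckert and Hänle [6], to compute the interaction energy of spinless hydrogen atoms coupled to the quantized radiation field. The coupling is minimal, there is no infrared regularization, and the ultraviolet cutoff lies at the Compton scale. We prove that, as the fine structure constant $\alpha$ tends to zero, the interaction of two distant atoms is given by the full Casimir–Polder integral. The relative error is uniformly small up to distances of any power of $1/\alpha$. This proves the crossover from the $R^{-6}$ law to the $R^{-7}$ law conjectured by Miyao and Spohn [21]. We also prove their conjecture on resolvent convergence, in norm and with a rate. The method applies to any number $M$ of atoms and identifies the leading non-additive $M$-body energy, including retardation.

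## 1 Introduction

This paper concerns hydrogen atoms with fixed nuclei which interact through Coulomb forces and through the quantized Maxwell field. Without the field, two atoms at a large distance $R$ have an interaction energy proportional to $-R^{-6}$. Casimir and Polder [9] included the field at fourth order of perturbation theory, in the dipole approximation. They found an integral formula which passes from $-R^{-6}$ to $-R^{-7}$ at about $1/\alpha$ Bohr radii. Miyao and Spohn [21] conjectured that this formula describes the true ground-state energy of the Pauli–Fierz Hamiltonian when $\alpha\to0$ and $R$ grows like a power of $1/\alpha$. We prove their conjecture and its analogue for $M$ atoms.

There are three obstacles. First, in atomic units the norm of the coupling function diverges as $\alpha\to0$. Second, the interaction energy can be smaller than any prescribed power of $\alpha$, so no expansion of the total energy to a fixed order can reach it on all scales. Third, the ground-state energy is not isolated in the spectrum.

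Our starting point is an idea of [6]. If Pizzo's induction over infrared cutoffs [24, 5] is carried out uniformly on a complex parameter domain, then the limiting eigenvalue is analytic on that domain. We use this as a quantitative tool. The atoms communicate only through photons of wavelength at least of order $R$, up to a small power of $\alpha$. We give each atom its own complex coupling constant $\lambda_j$ to these photons, and we prove analyticity for $|\lambda_j|$ up to almost $R^{3/2}$. Cauchy's inequalities then show that a single Taylor coefficient determines the $M$-body energy. The self-energies cancel without being computed.

Section 3 treats the ultraviolet photons. Section 4 constructs atoms dressed by their own short-wave photons, and Section 5 contains the multiscale analysis of their interaction. Section 6 compares this effective model with the Pauli–Fierz model. The main theorem is proved in Section 7.

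For Schrödinger operators without radiation, van der Waals forces were studied rigorously in [22, 18, 1]. The three-body term was obtained in [7], for a pseudo-relativistic kinetic energy. With radiation, the closest work is [20, 21]. There the energy is expanded in cumulants of a path integral, the higher cumulants are assumed to be negligible, and the crossover function is extracted from an approximation to the second one. Koppen [17] worked in the dipole approximation. Miyao [19] proved an $R^{-7}$ law in the dipole approximation with harmonic potentials, and Olivieri [23] treated an atom and a wall in an approximate model. The many-body formula that we prove is known in physics [3, 2, 25]. We know of no earlier proof of it, or of the crossover, for the Pauli–Fierz Hamiltonian.

Several other ingredients come from the literature: two-photon corrections to the self-energy [14, 8], localization of photons [10, 13], exponential decay [11], and the Power–Zienau–Woolley transformation [26, 27]. Symmetry was used to improve infrared estimates in [15, 4]. A different approach to analyticity, by spectral renormalization, is given in [12].

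### 1.1 The Pauli–Fierz model

We use atomic units, in which the speed of light is $1/\alpha$. Let $\mathcal F$ be the bosonic Fock space over $\mathfrak h=L^2(\mathbb R^3;\mathbb C^3)$, with vacuum $\Omega$, and set
$$\omega(k)=|k|/\alpha,\qquad H_f=d\Gamma(\omega),\qquad P_f=d\Gamma(k),\qquad \phi(f)=a(f)+a(f)^*.$$
Fix a real radial Schwartz function $\kappa$ with $\kappa(0)=1$. With $\Pi(k)=1-k\otimes k/|k|^2$, define
$$g(k)=\frac{\sqrt\alpha}{2\pi}\frac{\kappa(\alpha k)}{|k|^{1/2}},\qquad G_x(k)=g(k)e^{-ik\cdot x}\Pi(k),\qquad V_\alpha(x)=\frac1{2\pi^2}\int\frac{\kappa(\alpha k)^2}{|k|^2}e^{ik\cdot x}dk .$$
The vector potential $A(x)=\phi(G_x)$ has one component for each column of $G_x$. We write $A^+$ and $A^-$ for its creation and annihilation parts. The longitudinal modes are uncoupled and do not affect any ground-state energy.

For a set $Y=\{y_1,\dots,y_M\}\subset\mathbb R^3$ of nuclear positions, the Hamiltonian on $L^2(\mathbb R^{3M})\otimes\mathcal F$ is
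$$H_\alpha(Y)=\sum_{i=1}^M\Big(\tfrac12\big(p_i+A(x_i)\big)^2-\|g\|^2\Big)+H_f-\sum_{i,j}V_\alpha(x_i-y_j)+\sum_{i<j}\big(V_\alpha(x_i-x_j)+V_\alpha(y_i-y_j)\big).\tag{1.1}$$
Subtracting $\|g\|^2$ amounts to normal ordering. All Hamiltonians are defined by their quadratic forms (see Appendix A). For $M=1,2$, the operator (1.1) is the atomic-scale Hamiltonian of [21], up to a dilation of the photon momenta and the immaterial sign of $A$.

We write $H_{\rm el}(Y)$ for the Schrödinger operator obtained by deleting all field terms and replacing $V_\alpha(x)$ by $|x|^{-1}$. The hydrogen Hamiltonian is normalized as $h=\frac12p^2-|x|^{-1}+\frac12$. Its ground state $\psi_{\rm hy}$ has energy $0$, and its gap is $3/8$.

#### 1.1.1 Interaction energies

Let $E_\alpha(Y)=\inf\operatorname{spec}H_\alpha(Y)$ and $E_\alpha(\emptyset)=0$. For $M\ge2$, the *$M$-body energy* is
$$W_\alpha(Y)=\sum_{Z\subset Y}(-1)^{M-|Z|}E_\alpha(Z).\tag{1.2}$$
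For $M=2$ this is the usual interaction energy. In general it is the part of $E_\alpha(Y)$ that is not accounted for by smaller groups of atoms. Terms proportional to $|Z|$ cancel in (1.2).

#### 1.1.2 The ring formula

The polarizability of hydrogen at imaginary frequency and the retarded dipole tensor are
$$\mathfrak a(\xi)=\frac23\Big\langle x\psi_{\rm hy},\frac{h}{h^2+\xi^2}\,x\psi_{\rm hy}\Big\rangle,\qquad \mathsf T(q,y)=(\nabla\otimes\nabla-q^2)\frac{e^{-q|y|}}{|y|}.$$
One has $\mathfrak a(0)=9/2$ and $0<\mathfrak a(\xi)\le C(1+\xi^2)^{-1}$. With $z=q|y|$, the eigenvalues of $|y|^3\,\mathsf T(q,y)$ are
$$2(1+z)e^{-z}\ \text{ along } y,\qquad -(1+z+z^2)e^{-z}\ \text{ on } y^\perp .\tag{1.3}$$
We define
$$W^{\rm ring}_\alpha(Y)=-\frac1{4\pi}\sum_{(j_1,\dots,j_M)}\int_{\mathbb R}\mathfrak a(\xi)^M\operatorname{tr}\prod_{l=1}^M\mathsf T\big(\alpha|\xi|,y_{j_l}-y_{j_{l+1}}\big)\,d\xi .\tag{1.4}$$
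The sum runs over the $(M-1)!$ orderings of $1,\dots,M$ with $j_1=1$, and $j_{M+1}=1$.

## 2 Main results

The first result describes the limit $\alpha\to0$ on the atomic scale. It is proved in Section 3. Set
$$\Sigma=\tfrac14\big\langle A^+(0)^2\Omega,(\tfrac12P_f^2+H_f)^{-1}A^+(0)^2\Omega\big\rangle .$$
By scaling, $\Sigma$ does not depend on $\alpha$. It is the constant $a_0$ of [21].

**Proposition 2.1 (Ultraviolet limit).** *Let $M\ge1$ and $R_0>0$. For small $\alpha$, uniformly in all $Y$ whose points have mutual distances at least $R_0$,*
$$\big\|(H_\alpha(Y)+M\Sigma-i)^{-1}-(H_{\rm el}(Y)+H_f-i)^{-1}\big\|+\big|E_\alpha(Y)+M\Sigma-\inf\operatorname{spec}H_{\rm el}(Y)\big|\le C\sqrt\alpha .$$
*The same holds if all Coulomb terms are deleted from both operators.*

The last statement proves Conjecture 2.1 of [21], which asks for strong resolvent convergence when $M=1,2$.

Our main theorem is proved in Section 7.

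**Theorem 2.2 ($M$-body dispersion energy).** *Let $M\ge2$ and $\bar\gamma\ge1$. There are $\alpha_0,C>0$, depending only on $M$, $\bar\gamma$ and $\kappa$, with the following property. If $0<\alpha\le\alpha_0$ and $R=\min_{i\ne j}|y_i-y_j|$ satisfies $1\le R\le\alpha^{-\bar\gamma}$, then*
$$\big|W_\alpha(Y)-W^{\rm ring}_\alpha(Y)\big|\le C\Big(\alpha+\frac1R\Big)^{1/3}\frac{R^{-3M}}{1+\alpha R}.\tag{2.1}$$

For $M=2$, formula (1.3) gives $W^{\rm ring}_\alpha=-R^{-6}\,\Gamma_{\rm CP}(\alpha R)$, where
$$\Gamma_{\rm CP}(r)=\frac1\pi\int_0^\infty\mathfrak a(\xi)^2e^{-2r\xi}\big(3+6r\xi+5(r\xi)^2+2(r\xi)^3+(r\xi)^4\big)d\xi .$$
This function is continuous and positive on $[0,\infty)$, and $r\Gamma_{\rm CP}(r)\to\frac{23}{4\pi}\mathfrak a(0)^2$ as $r\to\infty$. It is therefore comparable to $(1+r)^{-1}$, and we obtain the following.

**Corollary 2.3 (Crossover).** *For two atoms, in the range of Theorem 2.2,*
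$$W_\alpha=-R^{-6}\,\Gamma_{\rm CP}(\alpha R)\Big(1+O\big((\alpha+R^{-1})^{1/3}\big)\Big).$$
*In particular, fix $r>0$ and $\gamma>1$, and put $R=\alpha^{1-\gamma}r$. As $\alpha\to0$,*
$$\alpha^2W_\alpha\sim\begin{cases}-\alpha^{6\gamma-4}\,\Gamma_{\rm CP}(0)\,r^{-6},&1<\gamma<2,\\[2pt] -\alpha^{8}\,\Gamma_{\rm CP}(r)\,r^{-6},&\gamma=2,\\[2pt] -\alpha^{7\gamma-6}\,\frac{23}{4\pi}\big(\frac92\big)^2r^{-7},&\gamma>2.\end{cases}$$

In the units of [21], $\alpha^2W_\alpha$ is the interaction energy at distance $\alpha^{-\gamma}r$, and $r^{-6}\Gamma_{\rm CP}(r)$ is the function $h_{\rm co}(r)$. These are the three laws conjectured in Section 2.2 of that paper. The case $\gamma=1$ is covered by Proposition 2.1.

**Remark 2.4.** For $M=3$, formula (1.4) passes from the Axilrod–Teller energy, of order $R^{-9}$, to a retarded energy of order $\alpha^{-1}R^{-10}$. Letting $\alpha\to0$ at fixed $Y$ in (2.1) also gives the leading $M$-body energy of $H_{\rm el}$, for every $M$. We do not treat electron spin, nor the limit $R\to\infty$ at fixed $\alpha$.

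## 3 Analysis of the ultraviolet photons

Throughout the paper, $\alpha$ is sufficiently small, and $C$ denotes constants that are independent of $\alpha$, $Y$ and all infrared cutoffs.

**Lemma 3.1.** *Let $\theta$ be a radial function with $0\le\theta\le1$ and $\theta(k)=1$ for $|k|\ge1$. Let $H$ be the operator (1.1) with $g$ replaced by $\theta g$, with $Y$ as in Proposition 2.1, and let $H^0=H_{\rm el}(Y)+H_f$. There is an operator $S$ which commutes with functions of the electron positions and satisfies $S^2=0$ and $\|S\|\le C\alpha$, and there is a constant $C_1$ with $H^0+C_1\ge1$, such that*
$$(1-C\sqrt\alpha)\,B\le H+M\Sigma+C_1\le(1+C\sqrt\alpha)\,B,\qquad B=(1+S)^*(H^0+C_1)(1+S).\tag{3.1}$$
*Modes on which $\theta$ vanishes may be omitted from the Fock space, and the Coulomb terms may be deleted.*

*Proof.* Let $T_0=\frac12\sum_ip_i^2+H_f$ and $\|\Psi\|_1=\|(T_0+1)^{1/2}\Psi\|$. We write $\approx$ for equality up to $C\sqrt\alpha\,\|\Psi\|_1^2$. The subscripts $<$ and $>$ refer to $|k|<1$ and $|k|\ge1$. Direct integration gives
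$$\|g\|\le C\alpha^{-1/2},\qquad\|\omega^{-1/2}g\|\le C\alpha^{1/2},\qquad\|\omega^{-1/2}g_<\|\le C\alpha .$$
By (A.1),
$$\|A^-\Psi\|\le C\sqrt\alpha\|\Psi\|_1,\qquad\|A_<^-\Psi\|\le C\alpha\|\Psi\|_1,\qquad\|A^+\Psi\|\le C\sqrt\alpha\|\Psi\|_1+C\alpha^{-1/2}\|\Psi\|.\tag{3.2}$$
The first and last bounds also hold for the parts $A_<$ and $A_>$.

Write $\Psi=u+\bar u$, where $u$ is the component without photons in $|k|\ge1$. Since $H_f\ge1/\alpha$ on the complementary subspace, $\|\bar u\|\le\sqrt\alpha\|\Psi\|_1$. The interaction of one electron with the field is
$$2\operatorname{Re}\,p\cdot A^-+A^+\cdot A^-+\operatorname{Re}\,A^-\cdot A^- .$$
By (3.2), the first two terms are $\approx0$. So are all terms with a factor $A^-_<$, and so is $\langle A_>^+\bar u,A_>^-\bar u\rangle$. Put $\Xi=\frac12A_>^+(0)^2\Omega$ and $\Xi_x=e^{-iP_f\cdot x}\Xi$. If $T$ denotes $H$ without its Coulomb terms, then
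$$\langle\Psi,T\Psi\rangle\approx\langle\Psi,T_0\Psi\rangle+2\operatorname{Re}\sum_i\langle\bar u,\Xi_{x_i}\otimes u\rangle .\tag{3.3}$$

We now complete the square. Set
$$\eta=(\tfrac12P_f^2+H_f)^{-1}\Xi,\qquad\eta_x=e^{-iP_f\cdot x}\eta,\qquad S\Psi=\sum_i\eta_{x_i}\otimes u .$$
We have $|\Xi(k,k')|\le C|g(k)g(k')|$ and $|\eta(k,k')|\le\alpha|\Xi(k,k')|/(|k|+|k'|)$. Rescaling both momenta by $\alpha$ yields
$$\|\eta\|\le C\alpha,\qquad\||P_f|\eta\|\le C,\qquad\langle\eta,\Xi\rangle=\Sigma+O(\alpha),\qquad\langle\eta,|P_f|^{-1}\Xi\rangle\le C\alpha .\tag{3.4}$$
Hence $\|S\|\le C\alpha$ and $\|S\Psi\|_1\le C\|\Psi\|_1$. Since $S^2=0$, the norms $\|(1+S)\Psi\|_1$ and $\|\Psi\|_1$ are uniformly equivalent.

In the sense of forms,
$$T_0Su=\sum_i\Xi_{x_i}\otimes u-\sum_i(P_f\eta_{x_i})\otimes p_iu+ST_0u .$$
Suppose that $v$ has at least one photon in $|k|\ge1$. Then $\|v\|\le\sqrt\alpha\|v\|_1$, and (3.4) gives $\|S^*v\|_1\le C\alpha\|v\|_1+C\|v\|$. The pairing of $v$ with the last two terms is therefore at most $C\sqrt\alpha\|v\|_1\|u\|_1$. Taking $v=\bar u$ and $v=Su$, and using (3.3), we obtain
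$$\langle(1+S)\Psi,T_0(1+S)\Psi\rangle\approx\langle\Psi,T\Psi\rangle+\sum_{i,j}\langle u,\Upsilon(x_i-x_j)u\rangle,\qquad\Upsilon(x)=\langle\eta,e^{iP_f\cdot x}\Xi\rangle .$$
By rotation invariance, $e^{iP_f\cdot x}$ may be replaced by $\sin(|P_f||x|)/(|P_f||x|)$ in $\Upsilon$. Thus $|\Upsilon(x)|\le C\alpha/|x|$, and the terms with $i\neq j$ are $\approx0$ by Hardy's inequality. The terms with $i=j$ add up to $\approx M\Sigma\|\Psi\|^2$.

It remains to insert the potentials. Newton's theorem gives $|V_\alpha(x)-|x|^{-1}|\le C\alpha|x|^{-2}$, so the smearing is negligible by Hardy's inequality. As $S$ acts pointwise in the electron positions, replacing $\Psi$ by $(1+S)\Psi$ changes the Coulomb energy by at most $C\alpha\|\Psi\|_1^2$. Finally, $H^0+C_1$ is uniformly comparable to $T_0+1$ for large $C_1$. This proves (3.1). ∎

*Proof of Proposition 2.1.* Invert (3.1) and use $(1+S)^{-1}=1-S$. This gives
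$$\|(H+M\Sigma+C_1)^{-1}-(H^0+C_1)^{-1}\|\le C\sqrt\alpha .\tag{3.5}$$
Both assertions follow, since $\inf\operatorname{spec}H^0$ is uniformly bounded. ∎

## 4 Dressed atoms and the effective Hamiltonian

### 4.1 Notation: scales and coupling functions

**Definition 4.1 (Parameters).** Let $\delta=1/(6M+2)$. Until the last step of Section 7 we assume $\alpha^{-\delta}\le R\le\alpha^{-\bar\gamma}$. We set
$$L=\alpha^{-\delta/(30M+18)},\qquad k_0=\frac LR,\qquad\sigma=\frac{k_0}\alpha,\qquad\tau=\frac{\min(1,\sigma)}{32},\qquad\beta=\max(\alpha,k_0)^{1/2}.$$

Each electron will be confined to distance $L$ from its nucleus. The photons shared by the atoms have wave number at most $k_0$ and frequency at most $\sigma$. The number $\tau$ bounds the spectral gap from below, and $\beta$ measures the error of the dipole approximation.

Note that $L^2k_0\le1$, that $\beta\to0$ as $\alpha\to0$, and that $|\log\sigma|\le C|\log\alpha|$. We write $O(\alpha^\infty)$ for quantities bounded by $C_n\alpha^n$ for every $n$.

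Fix smooth functions $\chi,\bar\chi:[0,\infty)\to[0,1]$ with $\chi^2+\bar\chi^2=1$, $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Put
$$\chi_{\rm s}=\chi(\omega/\sigma),\qquad\chi_{\rm h}=\bar\chi(\omega/\sigma),\qquad\chi_{\rm m}=\chi_{\rm h}\,\chi(\omega/2),\qquad\chi_{\rm u}=\chi_{\rm h}\,\bar\chi(\omega/2).$$
Thus the photons are divided into *soft* and *hard* ones, and the hard ones into *middle* and *ultraviolet* ones. The soft, middle and ultraviolet photons have separate Fock spaces, built over $\{\omega\le\sigma\}$, $\{\sigma/2\le\omega<2\}$ and $\{\omega\ge1\}$. Their fields are $\phi_{\rm s},\phi_{\rm m},\phi_{\rm u}$. The middle band is empty if $\sigma\ge4$.

Let $F_x=\int_0^1G_{tx}\,x\,dt\in\mathfrak h$ and $d(x)=x1_{|x|\le L}$. We define
$$f^{\rm el}_x=-i\omega F_x1_{|x|\le L},\qquad f_x^{\rm mag}=(G_x-\nabla_xF_x)1_{|x|\le L},\qquad f_x^{\rm dip}=-\frac i{2\pi}\omega^{1/2}\,\Pi\,d(x).$$
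Since $\omega g=\omega^{1/2}\kappa(\alpha k)/2\pi$ and $|G_x-\nabla_xF_x|\le C|g||k||x|$, we have
$$|f_x^{\rm el}|+|f_x^{\rm dip}|\le CL\omega^{1/2},\qquad|f_x^{\rm mag}|\le C\alpha L\omega^{1/2},\qquad\chi_{\rm s}|f_x^{\rm el}-f_x^{\rm dip}|\le C\beta L\omega^{1/2}.\tag{4.1}$$

### 4.2 The dressed atom

For $0\le\nu\le2$ let $\chi_{{\rm m},\nu}=\chi_{\rm m}1_{\omega\ge\nu}$. On the space of one electron, the ultraviolet photons and the middle photons with $\omega\ge\nu$, define
$$\begin{aligned}w_\nu&=p+\phi_{\rm u}(\chi_{\rm u}G_x)+\phi_{\rm m}(\chi_{{\rm m},\nu}f_x^{\rm mag}),\\K_\nu&=\tfrac12w_\nu^2-V_\alpha(x)+H_f+\phi_{\rm m}(\chi_{{\rm m},\nu}f_x^{\rm el})+U(x)-e_\nu,\\U(x)&=\|\omega^{-1/2}\chi_{\rm m}f_x^{\rm el}\|^2+\|\omega^{-1/2}\chi_{\rm s}f_x^{\rm el}\|^2 .\end{aligned}$$
The constant $e_\nu$ is chosen so that $\inf\operatorname{spec}K_\nu=0$. The *dressed atom* is $K=K_0$, and its velocity is $w=w_0$. Note that $K_\nu=K$ for $\nu\le\sigma/2$. Each $K_\nu$ is rotation invariant, and $w_\nu$ transforms as a vector.

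By (4.1), $0\le U\le C\beta$. Completing the square shows that $H_f+\phi_{\rm m}(\chi_{{\rm m},\nu}f^{\rm el}_x)+U\ge0$. Moreover $|V_\alpha|\le C/\alpha$, and the trial state $\psi^0=\psi_{\rm hy}\otimes\Omega$ gives $e_\nu\le C/\alpha$. Therefore
$$\|w_\nu u\|\le C\alpha^{-1/2}\|(K_\nu+1)^{1/2}u\|.\tag{4.2}$$

For $0\le\nu'<\nu$, write
$$K_{\nu'}=K'+\Delta,\qquad K'=K_\nu+H_f^{[\nu',\nu)},\qquad\Lambda=(K'+\nu)^{1/2},$$
where $H_f^{[\nu',\nu)}$ is the energy of the added middle photons. Apart from the constant $e_\nu-e_{\nu'}$, the form $\Delta$ consists of the electric field of these photons, their magnetic field times $w_\nu$, and half the square of their magnetic field. By (4.1), (4.2) and (A.2), these terms are bounded by $CL\alpha^{3/2}\nu\Lambda^2$. The variational principle then gives $|e_\nu-e_{\nu'}|\le CL\alpha^{3/2}\nu^2$. Hence
$$\|\Lambda^{-1}\Delta\Lambda^{-1}\|\le\alpha\nu .\tag{4.3}$$
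We call $\nu$ *dyadic* if $\nu\in\{2,1,\frac12,\dots\}$.

**Lemma 4.2.** *For dyadic $\nu$, the operator $K_\nu$ has a simple ground state $\psi_\nu$ and a gap of at least $\nu/8$. In particular, $K$ has a simple normalized ground state $\psi$ and a gap of at least $\tau$. With $K^0=h+H_f$ and a suitable phase of $\psi$,*
$$\|\psi-\psi^0\|+\|(K+1)^{-1}-(K^0+1)^{-1}\|\le C\beta .\tag{4.4}$$
*Moreover, $K\ge\frac14$ on functions supported in $|x|\ge8$.*

*Proof.* Up to $U$ and a constant, $K_2$ is the operator of Lemma 3.1 with $M=1$ and $\theta=\chi_{\rm u}$. On its Hilbert space, $h+H_f$ has gap $3/8$. By (3.5), $K_2$ has a simple ground state and a gap of at least $1/4$, and it satisfies the analogue of (4.4). Since $S$ preserves supports, (3.1) gives $K_2\ge\frac38-C\beta$ on functions supported in $|x|\ge8$.

Assume the first assertion for $\nu$, and take $\nu'=\nu/2$. Then $K'$ has the simple ground state $\psi_\nu\otimes\Omega$ and a gap of at least $\nu/8$. By (4.3), the second min-max value of $K_{\nu/2}$ is at least
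$$(1-2\alpha)\nu/8-2\alpha\nu\ge\nu/16 .$$
This closes the induction. The largest dyadic $\nu\le\sigma/2$ gives the gap $\tau$ for $K$.

If $\bar P$ projects onto the complement of $\psi_\nu\otimes\Omega$, then $\bar P\psi_{\nu/2}=-K'^{-1}\bar P\Delta\psi_{\nu/2}$. This vector has norm at most $C\alpha\nu$, and summation over $\nu$ gives the bound on $\psi-\psi^0$. The other two statements pass from $K_2$ to $K$ by (4.3) with $\nu=2$ and $\nu'=0$. ∎

The gap $\tau$ can be very small. The next lemma shows that the operators which couple the atom to soft photons barely feel this.

**Definition 4.3.** An *odd operator* is an operator $J=m_0(x)+m(x)\cdot w$ such that $\|m_0\|_\infty+\alpha^{-1/2}\|m\|_\infty\le1$ and, for some rotation $\mathcal R$ by the angle $\pi$,
$$m_0(\mathcal Rx)=-m_0(x),\qquad m(\mathcal Rx)=-\mathcal Rm(x).$$

**Lemma 4.4.** *Let $J$ be odd, and let $Q_\nu=1_{[0,\nu/32]}(K)$ for dyadic $\nu$. Then $\langle\psi,J\psi\rangle=0$ and*
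$$\|Q_\nu JQ_\nu\|\le C\alpha\nu .\tag{4.5}$$
*Furthermore, as a form,*
$$J=J'K^{1/2}+K^{1/2}J'',\qquad\|J'\|+\|J''\|\le C,\tag{4.6}$$
*where $J'$ and $J''$ depend linearly on $J$.*

*Proof.* We use (4.3) with $\nu'=0$. Let $P=|\psi_\nu\rangle\langle\psi_\nu|\otimes1$, $\bar P=1-P$ and $X=\bar PQ_\nu$. From $K=K'+\Delta$ we get
$$X=K'^{-1}\bar P\,(XK-\Delta Q_\nu).$$
We have $K'\ge\nu/8$ on the range of $\bar P$, and $\|\Lambda Q_\nu\|\le C\sqrt\nu$. It follows that $\|\Lambda X\|\le\frac14\|\Lambda X\|+C\alpha\nu^{3/2}$, and so
$$\|(K'+1)^{1/2}X\|\le C\alpha\nu .$$

Put $J_\nu=m_0+m\cdot w_\nu$. The rotation $\mathcal R$ reverses the sign of $J_\nu$ and multiplies $\psi_\nu$ by a phase. Thus $PJ_\nu P=0$, and likewise $\langle\psi,J\psi\rangle=0$. Consequently,
$$Q_\nu J_\nu Q_\nu=X^*J_\nu Q_\nu+Q_\nu PJ_\nu X .$$
By (4.2), this operator has norm at most $C\alpha\nu$. By (4.1) and (A.2), the same bound holds for $(J-J_\nu)Q_\nu$. This proves (4.5).

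Let $q_\nu=Q_\nu-Q_{\nu/2}$. For small $\nu$, $Q_\nu$ is the projection onto $\psi$. Hence
$$J=\Big[J(1-Q_2)+\sum_\nu Q_\nu Jq_\nu\Big]+\Big[(1-Q_2)JQ_2+\sum_\nu q_\nu JQ_{\nu/2}\Big].$$
Define $J'$ by multiplying the first bracket by $K^{-1/2}$ on the right. Define $J''$ by multiplying the second by $K^{-1/2}$ on the left. The terms outside the sums are then bounded by (4.2). The terms in the sums are bounded by $C\alpha\sqrt\nu$, which is summable. ∎

By rotation invariance, $\langle d_a\psi,e^{-|t|K}d_b\psi\rangle=\delta_{ab}\,c(t)$ for a scalar function $c$. Its Fourier transform is the polarizability of the dressed atom,
$$\mathfrak a_K(\xi)=\int e^{i\xi t}c(t)\,dt=2\operatorname{Re}\langle d_1\psi,(K+i\xi)^{-1}d_1\psi\rangle .$$

**Lemma 4.5.** *For all real $\xi$, we have $|\mathfrak a_K(\xi)-\mathfrak a(\xi)|\le CL^2\beta$ and $|\mathfrak a_K(\xi)|\le CL^2(1+|\xi|)^{-1}$.*

*Proof.* Let $u=d_1\psi$, and let $u^0$ be the first component of $x\psi^0$. Since $d_1/L$ is odd, $u\perp\psi$ and $\|Q_\nu u\|\le CL\alpha\nu$. At most $C|\log\alpha|$ of the projections $q_\nu$ are non-zero, so
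$$\|u\|+\|K^{-1}u\|\le CL .$$
This gives the second bound.

We also have $\|u^0\|+\|(K^0)^{-1}u^0\|\le C$, and $\|u-u^0\|\le CL\beta$ by (4.4). For $\xi\ne0$, put $\mathsf R=(K+i\xi)^{-1}$ and $\mathsf R^0=(K^0+i\xi)^{-1}$. Then
$$\langle u,\mathsf Ru\rangle-\langle u^0,\mathsf R^0u^0\rangle=\langle u,\mathsf R(u-u^0)\rangle+\langle u-u^0,\mathsf R^0u^0\rangle+\langle u,(\mathsf R-\mathsf R^0)u^0\rangle .$$
The first two terms are $O(L^2\beta)$. So is the third, by (4.4) and the identity
$$\mathsf R-\mathsf R^0=(K+1)\mathsf R\,\big[(K+1)^{-1}-(K^0+1)^{-1}\big]\,(K^0+1)\mathsf R^0 .$$
The case $\xi=0$ follows by continuity. ∎

### 4.3 The effective Hamiltonian

Take $M$ independent copies of the dressed atom, with positions $x_j$ and velocities $w^{(j)}$. Let $\mathsf K$ be the sum of their Hamiltonians. We couple them to one common soft field, whose energy is $H_f^{\rm s}$. For $\#\in\{{\rm el,mag,dip}\}$, set
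$$\Phi_j^\#=\phi_{\rm s}\big(\chi_{\rm s}e^{-ik\cdot y_j}f^\#_{x_j}\big).$$
For $\lambda\in\mathbb C^M$ and $\mu\in\mathbb C$, define $\mathsf H(\lambda,\mu)=\mathsf K+H_f^{\rm s}+I$, where
$$I=\sum_j\Big[\lambda_j\Phi_j^{\rm dip}+\lambda_j\mu\Big(\Phi_j^{\rm el}-\Phi_j^{\rm dip}+\tfrac12\big(w^{(j)}\cdot\Phi_j^{\rm mag}+\Phi_j^{\rm mag}\cdot w^{(j)}\big)\Big)+\tfrac12\lambda_j^2\mu^2(\Phi_j^{\rm mag})^2\Big].\tag{4.7}$$
The physical values are $\lambda_j=\mu=1$. Setting $\lambda_j=0$ decouples atom $j$, and setting $\mu=0$ gives the dipole approximation for the soft photons.

## 5 Ground-state multiscale analysis

### 5.1 Induction scheme

Let $\varepsilon\in(0,1)$ be a small constant, to be fixed below independently of $\alpha$ and $Y$. Set
$$\ell=\frac{\varepsilon}{Lk_0^{3/2}},\qquad\mathcal D=\{(\lambda,\mu):|\lambda_j|<\ell\text{ for all }j,\ |\mu|<\beta^{-1}\},\qquad\rho_n=16^{1-n}\tau\quad(n\ge1).$$
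For $n\ge1$, let $I^{(n)}$ and $\mathsf H^{(n)}$ be obtained by keeping only the soft photons with $\omega\ge\rho_n$, both in the coupling functions and in the Fock space. Put $I^{(0)}=0$ and $\mathsf H^{(0)}=\mathsf K$.

We construct functions $\mathcal E^{(n)}$ on $\mathcal D$, starting from $\mathcal E^{(0)}=0$, with three properties.

- **(P1)** $\mathcal E^{(n)}$ is an isolated, algebraically simple eigenvalue of $\mathsf H^{(n)}$. If $n\ge1$, then $|\mathcal E^{(n)}-\mathcal E^{(n-1)}|\le\rho_n/8$.
- **(P2)** Every $z\ne\mathcal E^{(n)}$ with $\operatorname{Re}(z-\mathcal E^{(n)})\le\rho_{n+1}/2$ belongs to the resolvent set, and $\|(\mathsf H^{(n)}-z)^{-1}\|\le4^n|z-\mathcal E^{(n)}|^{-1}$.
- **(P3)** $\mathcal E^{(n)}$ is analytic on $\mathcal D$.

**Theorem 5.1 (Multiscale analysis).** *If $\varepsilon$ is small enough, then (P1)–(P3) hold for all $n\ge0$. The limit $\mathcal E=\lim_n\mathcal E^{(n)}$ is uniform and analytic on $\mathcal D$, and $|\mathcal E|\le\tau$. For real parameters, $\mathcal E=\inf\operatorname{spec}\mathsf H$.*

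### 5.2 Proof of Theorem 5.1

#### 5.2.1 Key estimate

Let $N=(\mathsf K+H_f^{\rm s}+\tau)^{1/2}$.

**Lemma 5.2.** *On $\mathcal D$, for all $n\ge0$,*
$$\|N^{-1}(I^{(n+1)}-I^{(n)})N^{-1}\|+\|N^{-1}(I-I^{(n)})N^{-1}\|\le C\varepsilon\,64^{-n},$$
*with $C$ independent of $\varepsilon$.*

*Proof.* The photons added in either difference have $\omega\le\nu$, where $\nu=\rho_n$ for $n\ge1$ and $\nu=\sigma$ for $n=0$. In both cases,
$$\ell L(\alpha\nu)^{3/2}\le C\varepsilon\,64^{-n}.$$
We also have $H_f^{\rm s}+\sigma\le(\sigma/\tau)N^2$ and $\alpha\sigma/\tau=32\beta^2$. By (4.1) and (A.2), the magnetic field restricted to any band inside $\{\omega\le\nu\}$ therefore satisfies
$$\|\lambda_j\mu\,\Phi_j^{\rm mag}N^{-1}\|\le C\sqrt\alpha\,\varepsilon\,64^{-n}.\tag{5.1}$$
This settles the quadratic terms of (4.7): in a difference of squares, one factor obeys (5.1), and the other obeys (5.1) with $n=0$.

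The linear terms are finite sums of forms $\int J(k)a^\#(k)\,dk$ and of adjoints of such forms. Here $a^\#$ is a Cartesian component of $a$ or $a^*$. We claim that $J(k)$ is an odd operator of one atom, multiplied by a number of modulus at most $C\ell L\omega^{1/2}$.

The size follows from (4.1) and $|\mu|\sqrt\alpha\le|\mu|\beta\le1$. For the symmetry, let $\mathcal R$ be the rotation by $\pi$ about $k$. It preserves $k\cdot x$ and reverses the range of $\Pi(k)$. Each component of $F_x(k)$ and of $f^{\rm dip}_x(k)$ thus changes sign under $x\mapsto\mathcal Rx$. The gradients of the former, and the rows of $G_x(k)$, transform like $m$ in Definition 4.3. This proves the claim.

Insert (4.6), and let the photon operator act on the vector that does not carry $K^{1/2}$. By (A.2), the linear terms between two vectors $u'$ and $u$ are bounded by
$$C\ell L(\alpha\nu)^{3/2}\Big(\|\mathsf K^{1/2}u'\|\,\|(H_f^{\rm s}+\nu)^{1/2}u\|+\|(H_f^{\rm s}+\nu)^{1/2}u'\|\,\|\mathsf K^{1/2}u\|\Big).$$
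This is the required bound whenever $\nu\le32\tau$.

The only remaining case is $n=0$ and $\sigma>1$, where $\tau=1/32$. In the electric and dipole terms, move each creation operator to the other side and use the first inequality of (A.1). The result is at most $C\varepsilon\|Nu'\|\|Nu\|$. For the terms containing $w^{(j)}$, use (4.2) and (5.1). ∎

We take $\varepsilon$ so small that $N^{-1}I^{(n)}N^{-1}$ and $N^{-1}IN^{-1}$ have norm at most $1/2$. The Hamiltonians are then m-sectorial and form analytic families of type (B). An isolated simple eigenvalue of such a family depends analytically on the parameters [16, Chapter VII].

#### 5.2.2 Induction step

For $n=0$, the three properties follow from Lemma 4.2 and the spectral theorem. Assume them for some $n\geq0$. We divide all energies by $\tau$, so that $\tau=1$ and $\rho_{n+1}=16^{-n}$.

Let $\mathsf H'$ be the sum of $\mathsf H^{(n)}$ and the free energy of the photons added at step $n+1$. The spectral values $t$ of that free energy lie in $\{0\}\cup[\rho_{n+1},\infty)$, and $t=0$ corresponds to the vacuum. Write $\zeta=z-\mathcal E^{(n)}$, and consider the region
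$$\operatorname{Re}\zeta\le\rho_{n+1}/2,\qquad|\zeta|\ge\rho_{n+1}/8 .\tag{5.2}$$
There $|\zeta-t|\ge|\zeta|$. By (P2), the resolvent $\mathsf R'=(\mathsf H'-z)^{-1}$ satisfies
$$\|\mathsf R'\|\le4^n/|\zeta|\le8\cdot64^n .$$
The Riesz projection of $\mathsf H'$ for the circle $|\zeta|=\rho_{n+1}/8$ has rank one, because only $t=0$ contributes to it.

In (5.2) we have $\operatorname{Re}z\le1$, and hence
$$\operatorname{Re}\langle u,(\mathsf H'-z)u\rangle\ge\tfrac12\|Nu\|^2-2\|u\|^2 .$$
Apply this to $u=\mathsf R'f$, to $u=\mathsf R'^*f$, and then to $u=\mathsf R'Nf$. We obtain
$$\|N\mathsf R'\|^2+\|\mathsf R'N\|^2\le C\,64^n\,\frac{4^n}{|\zeta|},\qquad\|N\mathsf R'N\|\le C\,64^n .$$

For $s\in[0,1]$, let $B_s=sN^{-1}(I^{(n+1)}-I^{(n)})N^{-1}$. By Lemma 5.2, $\|N\mathsf R'N\|\,\|B_s\|\le C\varepsilon$, uniformly in $n$. For small $\varepsilon$, the operator
$$\big(\mathsf H'+s(I^{(n+1)}-I^{(n)})-z\big)^{-1}=\mathsf R'-\mathsf R'N\,B_s\,(1+N\mathsf R'NB_s)^{-1}N\mathsf R'$$
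therefore exists on (5.2) and has norm at most $2\cdot4^n/|\zeta|$.

The rank of the Riesz projection does not depend on $s$. Thus $\mathsf H^{(n+1)}$ has exactly one spectral point in the half-plane $\operatorname{Re}\zeta\le\rho_{n+1}/2$. It is a simple eigenvalue $\mathcal E^{(n+1)}$ inside the circle. This proves (P1) and (P3) for $n+1$.

We obtain (P2) from the maximum modulus principle, as in [6]. The function
$$z\mapsto(z-\mathcal E^{(n+1)})(\mathsf H^{(n+1)}-z)^{-1}$$
is bounded by $4^{n+1}$ on (5.2), since $|z-\mathcal E^{(n+1)}|\le2|\zeta|$ there. It extends analytically to the excluded disc, so the bound holds on the whole half-plane. That half-plane contains the one required at step $n+1$.

By (P1), the functions $\mathcal E^{(n)}$ converge uniformly and $|\mathcal E|\le\tau$. The limit is analytic by (P3). For real parameters, (P2) shows that $\mathcal E^{(n)}=\inf\operatorname{spec}\mathsf H^{(n)}$. Adding uncoupled photons does not change this infimum, so it converges to $\inf\operatorname{spec}\mathsf H$ by Lemma 5.2. ∎

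## 6 Comparison with the Pauli–Fierz Hamiltonian

For $Z\subset Y$, let $1_Z\in\{0,1\}^M$ be its indicator vector. The point $(1_Z,1)$ belongs to $\mathcal D$ for small $\alpha$.

**Proposition 6.1.** *For every $Z\subset Y$,*
$$E_\alpha(Z)=|Z|\,(e_0-\|g\|^2)+\mathcal E(1_Z,1)+O(\alpha^\infty).$$

*Proof.* Atoms outside $Z$ contribute zero to $\mathcal E(1_Z,1)$. The argument uses only that the nuclear distances are at least $R$, so we write it for $Z=Y$.

*Step 1: Localization of the electrons.* Let $\varrho=\min_\pi\max_i|x_i-y_{\pi(i)}|$, where $\pi$ runs over the permutations. We claim that there are constants $c_0,r_0>0$ such that, for large $R$,
$$H_{\rm el}(Y)\ge-\tfrac M2+2c_0\quad\text{on functions supported in }\{\varrho\ge r_0\}.\tag{6.1}$$
The argument is standard; compare [1].

Choose a quadratic partition of unity on $\mathbb R^3$ with gradients of order $1/r_0$. It has one member supported in each ball $B(y_j,r_0)$, and one member vanishing on all balls $B(y_j,r_0/2)$. The product partition assigns each electron to a nucleus or declares it free. On $\{\varrho\ge r_0\}$, no bijective assignment to the nuclei occurs.

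Apply the IMS formula (A.3). Drop all repulsions except those between electrons at the same nucleus. At a cost $C/r_0$, drop all attractions except those to the assigned nucleus. A free electron then has energy at least $0$, and a single bound electron has energy at least $-\frac12$.

Two electrons at one nucleus have lowest energy $E_->-1$, since $-1$ is an isolated simple eigenvalue without the repulsion and the repulsion is strictly positive. Averaging over pairs, $n\ge2$ electrons at one nucleus have energy at least $nE_-/2$. Every non-bijective assignment has a free electron or such a group. This proves (6.1) for large $r_0$.

A product of hydrogen ground states gives $\inf\operatorname{spec}H_{\rm el}(Y)\le-\frac M2+C/R$. By (3.1), $H_\alpha(Y)\ge E_\alpha(Y)+c_0$ on functions supported in $\{\varrho\ge r_0\}$. Lemma A.1 now allows us to impose Dirichlet conditions on $\{\varrho<L\}$, with error $O(\alpha^\infty)$.

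This set has $M!$ equivalent components. We keep one and write the electron positions as $y_j+x_j$, with $|x_j|<L$. The Dirichlet conditions remain in force until Step 4.

*Step 2: Separation of the hard photons.* This step is void for one atom. Consider the one-photon space $L^2(\{\omega\le\sigma\};\mathbb C^3)\oplus(\mathfrak h\otimes\mathbb C^M)$. Given unit vectors $n_1,\dots,n_M\in\mathbb R^M$, let electron $j$ couple through
$$\chi_{\rm s}G_{y_j+x_j}\oplus\big(\chi_{\rm h}G_{y_j+x_j}\otimes n_j\big).$$
Call the Hamiltonian $H[n]$ and its ground-state energy $E[n]$.

If all $n_j$ coincide, then $E[n]$ is the Dirichlet energy from Step 1. Indeed, $f\mapsto\chi_{\rm s}f\oplus(\chi_{\rm h}f\otimes n_1)$ is an isometry that intertwines $\omega$, and the remaining modes are uncoupled. We show that, for any two choices $n$ and $n'$,
$$E[n']\le E[n]+O(\alpha^\infty).\tag{6.2}$$

Call a function $u(k)$, with values in a Hilbert space, *concentrated at $y_j$* if it vanishes for $|k|<k_0/2$ and
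$$\big\|\partial_k^m\big(e^{ik\cdot y_j}u(k)\big)\big\|\le C_m\,\alpha^{-C}k_0^{-|m|}(1+|k|)^{-4}$$
for all multi-indices $m$, with an exponent $C$ independent of $m$. Recall that $k_0R=L$ is a negative power of $\alpha$. By Plancherel's theorem, the position-space versions of $u$, $ku$ and $\omega u$ then have norm $O(\alpha^\infty)$ outside $B(y_j,R/4)$. The function $\chi_{\rm h}G_{y_j+x_j}$ is concentrated at $y_j$, uniformly for $|x_j|<L\le1/k_0$.

Choose a normalized $\Psi$ in the spectral subspace of $H[n]-E[n]$ for $[0,\vartheta]$, where $0<\vartheta<\min(1,\sigma/4)$. We may assume that it has no hard photons in the uncoupled region $|k|<k_0/2$. Let $u(k)=a(k)\Psi$ for the hard photons, and let $v_j$ be the velocities in $H[n]$. Lemma A.2 gives $u=\sum_ju_j$, where
$$u_j(k)=-\int_0^\infty e^{-t(H[n]-E[n]+\omega(k))}\,\big(\chi_{\rm h}G_{y_j+x_j}(k)\,v_j\otimes n_j\big)\,e^{t(H[n]-E[n])}\Psi\,dt .$$
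As in (4.2), $\|v_je^{t(H[n]-E[n])}\Psi\|\le C\alpha^{-1/2}e^{t\vartheta}$. On the support of $\chi_{\rm h}$ we have $\vartheta\le\omega/2$ and
$$|\partial_k^me^{-t\omega}|\le C_mk_0^{-|m|}e^{-3t\omega/4}.$$
Hence $u_j$ is concentrated at $y_j$, uniformly in $\vartheta$. In particular, the expected number $\|u\|^2$ of hard photons is at most $C\alpha^{-C}$.

Pick $O_j\in SO(M)$ with $O_jn_j=n_j'$. Since $SO(M)$ is connected, there is a smooth map $O:\mathbb R^3\to SO(M)$ with $|\nabla O|\le C$ which equals $O_j$ on $B(y_j,R/4)$. Let it act on $\mathfrak h\otimes\mathbb C^M$ by multiplication in position space. We use the second quantization $\Gamma(O)\Psi$ as a trial state for $H[n']$.

The potential energy and the soft field energy are unchanged. The map $O$ carries the old hard coupling functions to the new ones, up to $O(\alpha^\infty)$ in norm. By the bound on the photon number, the kinetic energies change by $O(\alpha^\infty)$. Finally, $(O-O_j)u_j$ is $O(\alpha^\infty)$ in $H^1$, and cross terms between functions concentrated at different nuclei are $O(\alpha^\infty)$. The new hard field energy is therefore
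$$\langle Ou,\omega Ou\rangle=\sum_j\langle u_j,\omega u_j\rangle+O(\alpha^\infty)=\langle u,\omega u\rangle+O(\alpha^\infty).$$
Letting $\vartheta\to0$ proves (6.2).

Since (6.2) holds in both directions, we may take the $n_j$ orthonormal. Each atom then has its own hard field. We translate that field by $-y_j$, and split it isometrically into middle and ultraviolet photons using $\chi_{\rm h}^2=\chi_{\rm m}^2+\chi_{\rm u}^2$.

*Step 3: Change of gauge.* Let $F$ be the position-dependent one-photon vector with soft component $\sum_j\chi_{\rm s}e^{-ik\cdot y_j}F_{x_j}$, and with component $\chi_{\rm m}F_{x_j}$ in the middle field of atom $j$. By the symmetry $k\mapsto-k$, all inner products of $F$, its derivatives and the coupling functions are real. The corresponding fields commute. Conjugation with $e^{i\phi(F)}$ preserves the form domain and acts by
$$p_j\mapsto p_j-\phi(\nabla_jF),\qquad H_f\mapsto H_f+\phi(-i\omega F)+\|\omega^{1/2}F\|^2 .$$
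By the definitions of Section 4, the transformed form equals $\mathsf H(1_Y,1)+M(e_0-\|g\|^2)$, plus one scalar term for each pair $i<j$. That term is the Coulomb interaction of the two atoms plus their cross term in $\|\omega^{1/2}F\|^2$.

To compute it, put
$$P_j(k)=x_j\int_0^1e^{-ik\cdot(y_j+tx_j)}dt,\qquad c_j(k)=ik\cdot P_j(k)=e^{-ik\cdot y_j}-e^{-ik\cdot(y_j+x_j)}.$$
Since $2\omega g^2=\kappa(\alpha k)^2/2\pi^2$, the pair term is
$$\frac1{2\pi^2}\int\kappa(\alpha k)^2\Big(\frac{\overline{c_i}c_j}{|k|^2}+\chi_{\rm s}^2\,\overline{P_i}\cdot\Pi P_j\Big)dk=\frac1{2\pi^2}\int\kappa(\alpha k)^2\Big(\chi_{\rm h}^2\frac{\overline{c_i}c_j}{|k|^2}+\chi_{\rm s}^2\,\overline{P_i}\cdot P_j\Big)dk .$$
The right side consists of Fourier transforms of functions that are smooth on the scale $k_0$, evaluated at distances at least $R/2$. Repeated integration by parts shows that it is $O(\alpha^\infty)$.

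*Step 4: Removal of the Dirichlet conditions.* By Lemma 4.2 and the IMS formula, $\mathsf K\ge\frac15$ on functions supported in $\{\max_j|x_j|\ge r_0\}$, for a large constant $r_0$. Since $\pm I\le\frac12N^2$, we have $\mathsf H(1_Y,1)\ge\frac1{10}-\frac1{64}$ on such functions, while $\mathcal E(1_Y,1)\le\frac1{32}$. By Lemma A.1, the Dirichlet energy of $\mathsf H(1_Y,1)$ is $\mathcal E(1_Y,1)+O(\alpha^\infty)$. ∎

## 7 Analyticity and the interaction energy

Expand $\mathcal E(\lambda,\mu)=\sum\mathcal E_{\mathbf n,m}\lambda^{\mathbf n}\mu^m$. Let $\mathcal E_*$ be the coefficient with $\mathbf n=(2,\dots,2)$ and $m=0$.

**Lemma 7.1.** *We have $|W_\alpha(Y)-\mathcal E_*|\le CL^{2M}\beta\,\tau k_0^{3M}$.*

*Proof.* By Proposition 6.1,
$$W_\alpha(Y)=\sum_{Z\subset Y}(-1)^{M-|Z|}\mathcal E(1_Z,1)+O(\alpha^\infty).$$
The alternating sum is the sum of those $\mathcal E_{\mathbf n,m}$ for which every $n_j\ge1$.

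For real parameters with $\lambda_j=0$, the ground state of $\mathsf H^{(n)}$ contains the ground state $\psi$ of atom $j$ as a tensor factor. The terms of (4.7) that are linear in $\lambda_j$ have zero expectation in $\psi$, by Lemma 4.4. Thus $\partial_{\lambda_j}\mathcal E^{(n)}=0$ at $\lambda_j=0$, and the same holds for $\mathcal E$. Only coefficients with every $n_j\ge2$ remain.

By Theorem 5.1 and Cauchy's inequalities, $|\mathcal E_{\mathbf n,m}|\le\tau\ell^{-|\mathbf n|}\beta^m$. The remaining coefficients other than $\mathcal E_*$ therefore sum to at most $C\tau\ell^{-2M}(\ell^{-1}+\beta)$. Since $\ell^{-1}=Lk_0^{3/2}/\varepsilon\le C\beta$, the claim follows. ∎

**Lemma 7.2.** *The coefficient $\mathcal E_*$ is given by (1.4), with $\mathfrak a$ replaced by $\mathfrak a_K$ and $\mathsf T$ replaced by*
$$\mathsf T_{\rm s}(q,y)=\frac1{2\pi^2}\int\chi_{\rm s}^2\,\frac{|k|^2-k\otimes k}{|k|^2+q^2}\,e^{ik\cdot y}dk .$$

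*Proof.* Fix $n\geq1$ and put $\mu=0$. Let $\Psi_0=\psi^{\otimes M}\otimes\Omega$ and $\mathcal Z_T(\lambda)=\langle\Psi_0,e^{-T\mathsf H^{(n)}}\Psi_0\rangle$. Because of the gap, for $\lambda$ in a small complex neighborhood of $0$,
$$\mathcal Z_T(\lambda)=e^{-T\mathcal E^{(n)}}\big(\langle\Psi_0,P^{(n)}\Psi_0\rangle+o(1)\big)\qquad(T\to\infty)$$
uniformly, where $P^{(n)}$ is the Riesz projection. Hence $-T^{-1}\log\mathcal Z_T$ converges to $\mathcal E^{(n)}$ together with its Taylor coefficients.

The interaction is $\sum_j\lambda_j\,d(x_j)\cdot\mathsf E_j$. Here $d$ is bounded, and the $\mathsf E_j$ are free fields with imaginary-time covariance
$$D(t,y_i-y_j)=\frac1{4\pi^2}\int_{\omega\ge\rho_n}\chi_{\rm s}^2\,\omega\,e^{-\omega|t|}\,\Pi(k)\,e^{ik\cdot(y_i-y_j)}dk .$$
Expand $\mathcal Z_T$ by Duhamel's formula. Each expectation factorizes over the atoms and the field, and terms of first order in some $\lambda_j$ vanish. For $Z\subset\{1,\dots,M\}$, the coefficient of $\prod_{j\in Z}\lambda_j^2$ is
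$$2^{-|Z|}\int_{[0,T]^{2|Z|}}\Big\langle\prod_{j\in Z}\mathsf E_j(t_j)\cdot\mathsf E_j(t_j')\Big\rangle\prod_{j\in Z}c(t_j-t_j')\,dt_j\,dt_j',$$
where the bracket is the time-ordered vacuum expectation.

By Wick's theorem, the bracket is a sum over pairings. Each pairing divides $Z$ into rings, and its integral factorizes over these rings. The coefficient of $\prod_{j=1}^M\lambda_j^2$ in $\log\mathcal Z_T$ thus consists of the pairings that form a single ring.

Such a pairing is specified by an ordering as in (1.4) and by a choice of incoming leg at each atom. Each pairing arises twice, once for each direction of traversal. Every ordering therefore has weight $2^{-M}\cdot2^M\cdot\frac12=\frac12$.

The functions $c$ and $D$ decay exponentially in time. After division by $T$, the contribution of one ordering converges to
$$\frac12\int\frac{d\xi}{2\pi}\,\mathfrak a_K(\xi)^M\operatorname{tr}\prod_l\widehat D(\xi,y_{j_l}-y_{j_{l+1}}).$$
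The Fourier transform of $e^{-\omega|t|}$ is $2\omega/(\omega^2+\xi^2)$. So $\widehat D(\xi,y)$ is $\mathsf T_{\rm s}(\alpha|\xi|,y)$ with the integration restricted to $\omega\ge\rho_n$. Both satisfy
$$|\widehat D(\xi,y)|+|\mathsf T_{\rm s}(\alpha|\xi|,y)|\le Ck_0^3\min(1,\sigma^2/\xi^2).\tag{7.1}$$
We let $n\to\infty$, using dominated convergence and Theorem 5.1. ∎

**Lemma 7.3.** *We have $|\mathcal E_*-W^{\rm ring}_\alpha(Y)|\le CL^{2M+1}\beta\,\tau k_0^{3M}$.*

*Proof.* As $M\ge2$, Lemma 4.5 gives $|\mathfrak a_K^M-\mathfrak a^M|\le CL^{2M}\beta(1+|\xi|)^{-1}$. Moreover,
$$\int_{\mathbb R}\frac{\min(1,\sigma^2/\xi^2)}{1+|\xi|}\,d\xi\le C\tau\,(1+|\log\sigma|)\le C\tau L .$$
By (7.1), replacing $\mathfrak a_K$ by $\mathfrak a$ costs no more than the asserted error.

To replace $\mathsf T_{\rm s}$ by $\mathsf T$, it suffices to show that, for $|y|\ge R$ and all $m$,
$$|\mathsf T_{\rm s}(q,y)-\mathsf T(q,y)|\le C_mL^{-m}k_0^3\min(1,k_0^2/q^2).\tag{7.2}$$
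By scaling we may take $k_0=1$ and $|y|\ge L$. For $q\le1$, the difference is, up to a constant factor, the Fourier transform of
$$\bar\chi(|k|)^2\,\frac{|k|^2-k\otimes k}{|k|^2+q^2}.$$
This is a smooth symbol of order zero, uniformly in $q$, so its Fourier transform is $O(|y|^{-m})$. For $q\ge1$, the compactly supported symbol of $\mathsf T_{\rm s}$ and all its derivatives are $O(q^{-2})$, while $|\mathsf T(q,y)|\le Cq^2e^{-q|y|}$. This proves (7.2). The resulting error is $O(\alpha^\infty)$. ∎

*Proof of Theorem 2.2.* First let $R\ge\alpha^{-\delta}$. Definition 4.1 gives
$$\tau\le\frac{2L}{1+\alpha R},\qquad k_0^{3M}=L^{3M}R^{-3M},\qquad\beta\le L\,(\alpha+R^{-1})^{1/2}.$$
By Lemmas 7.1 and 7.3,
$$|W_\alpha(Y)-W_\alpha^{\rm ring}(Y)|\le CL^{5M+3}(\alpha+R^{-1})^{1/2}\frac{R^{-3M}}{1+\alpha R}.$$
Since $L^{5M+3}=\alpha^{-\delta/6}$ and $\alpha+R^{-1}\le2\alpha^\delta$, this proves (2.1).

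Now let $1\le R<\alpha^{-\delta}$, so that $\alpha R\le1$. For bounded $R$, the claim follows from the boundedness of $W_\alpha$ and $W_\alpha^{\rm ring}$. For large $R$, put $\alpha'=R^{-1/\delta}=R^{-6M-2}>\alpha$. The case already proved applies to $\alpha'$ and gives
$$|W_{\alpha'}(Y)-W_{\alpha'}^{\rm ring}(Y)|\le CR^{-3M-1/3}.$$
By Proposition 2.1, applied to every subset of $Y$,
$$|W_\alpha(Y)-W_{\alpha'}(Y)|\le C\sqrt{\alpha'}=CR^{-3M-1}.$$
Finally, (1.3) gives $|\mathsf T|\le C|y|^{-3}$ and $|\partial_q\mathsf T|\le C|y|^{-2}$. Since $\int\mathfrak a(\xi)^M|\xi|\,d\xi<\infty$,
$$|W_\alpha^{\rm ring}(Y)-W_{\alpha'}^{\rm ring}(Y)|\le C\alpha'R^{1-3M}\le CR^{-3M-1}.$$
These three bounds imply (2.1). ∎

## Appendix A: Quadratic forms and standard estimates

Let $J(k)$ be bounded operators that commute with the photon variables under consideration, and put $\mathsf m^2=\int\|J(k)\|^2\omega^{-1}dk$. The Cauchy–Schwarz inequality and the commutation relations give
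$$\Big\|\int J(k)a(k)\,dk\;u\Big\|\le\mathsf m\|H_f^{1/2}u\|,\qquad\Big\|\int J(k)a(k)^*dk\;u\Big\|^2\le\mathsf m^2\|H_f^{1/2}u\|^2+\|u\|^2\int\|J(k)\|^2dk .\tag{A.1}$$
In particular, if $\|J(k)\|\le\omega^{1/2}1_{\omega\le\nu}$, then
$$\mathsf m\le C(\alpha\nu)^{3/2},\qquad\Big\|\int J(k)a^\#(k)\,dk\;u\Big\|\le C(\alpha\nu)^{3/2}\|(H_f+\nu)^{1/2}u\|.\tag{A.2}$$

Apart from the family $\mathsf H(\lambda,\mu)$ at unphysical parameter values, the interacting Hamiltonians of this paper have the form
$$H=\tfrac12\sum_jv_j^2+H_f+\phi(f_0)+V,\qquad v_j=p_j+\phi(f_j).$$
Here $V$ is bounded, and the norms $\|(1+\omega^{-1/2})f_j\|$ are bounded in the electron positions. By (A.1) and $\|p_ju\|\le\|v_ju\|+\|\phi(f_j)u\|$, the form of $H$ is closed on the form domain of $\frac12\sum_jp_j^2+H_f$. This holds with or without Dirichlet conditions. For every bounded real Lipschitz function $\zeta$ of the positions, the product rule gives the IMS formula
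$$\langle\zeta\Psi,H\zeta\Psi\rangle=\operatorname{Re}\langle\zeta^2\Psi,H\Psi\rangle+\tfrac12\||\nabla\zeta|\Psi\|^2 .\tag{A.3}$$
Write $E=\inf\operatorname{spec}H$.

**Lemma A.1.** *Let $\varrho\ge0$ be a 1-Lipschitz function of the positions. Suppose that $H\ge E+c_0$ on functions supported in $\{\varrho\ge r_0\}$. For large $L$, the Dirichlet energy on $\{\varrho<L\}$ lies in $[E,E+Ce^{-bL}]$. The constants $b,C>0$ depend only on $c_0$ and $r_0$.*

*Proof.* Choose $b>0$ with $b+b^2\le c_0/2$, and let $Q=1_{[0,b]}(H-E)$. Put
$$\zeta=\min\big(1,(\varrho-r_0)_+\big)\,e^{b\min(\varrho,n)}.$$
For normalized $\Psi=Q\Psi$, formula (A.3) gives
$$c_0\|\zeta\Psi\|^2\le b\|\zeta Q\|^2+b^2\|\zeta Q\|^2+C .$$
Take the supremum over $\Psi$ and let $n\to\infty$. This yields $\|e^{b\varrho}Q\|\le C$.

Now apply (A.3) with a cutoff that equals $1$ for $\varrho\le L-2$ and $0$ for $\varrho\ge L-1$. Take $\Psi$ in the spectral subspace of $H-E$ for $[0,\vartheta]$, and let $\vartheta\to0$. ∎

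**Lemma A.2.** *Suppose that $f_0=0$ and that each $f_j(k)$ is smooth and divergence free in $x_j$. Let $\Psi$ belong to the spectral subspace of $H-E$ for $[0,\vartheta]$. Then, for almost every $k$ with $\omega(k)>\vartheta$,*
$$a(k)\Psi=-\int_0^\infty e^{-t(H-E+\omega(k))}\sum_jf_j(k)\,v_j\,e^{t(H-E)}\Psi\,dt .$$

*Proof.* Let $\varphi$ be a bounded one-photon function with compact support in $\{\omega>\vartheta\}$. The Weyl operators $e^{is\phi(\varphi)}$ preserve the form domain, and they transform the form of $H$ into a quadratic polynomial in $s$. Differentiate at $s=0$ between vectors in the operator domain, and do the same with $i\varphi$. This gives the pull-through relation
$$[a(k),H]=\omega(k)a(k)+\sum_jf_j(k)v_j$$
in the weak sense, after smearing with $\bar\varphi$.

The integrand in the lemma is therefore the $t$-derivative of $e^{-t(H-E+\omega(k))}a(k)e^{t(H-E)}\Psi$. After smearing, this vector tends to zero as $t\to\infty$, by (A.1) and the support of $\varphi$. Integration over $t$ completes the proof. ∎
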